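\documentclass[11pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amsfonts,amsthm}
\usepackage[ruled,noend,linesnumbered]{algorithm2e}
\DontPrintSemicolon
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\E}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calU}{\mathcal{U}}

\title{Online Rounding Schemes for Matching under Edge Arrivals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An \emph{online rounding scheme} for matching receives a fractional matching piece by piece and must irrevocably build an integral matching that contains every edge with probability at least a fixed multiple of its value.
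Factors above $1/2$ are known for vertex arrivals in bipartite graphs and for solutions whose values are all small.
For arbitrary solutions under \emph{edge arrivals}, the best known factor has been the $1/2$ given by a union bound.
Correspondingly, the best known bound for coloring the edges of a multigraph online has been the $2\Delta-1$ colors of the greedy algorithm.

We break this barrier with a $0.513$-competitive scheme for general graphs.
The scheme combines adaptive decisions with unconditional marks, an idea that Byrka and Shin used for edge cover.
For bipartite graphs we obtain the factor $(1+\e^{-2})/2>0.567$.
As consequences, multigraphs of maximum degree $\Delta\ge C\log n$ can be edge-colored online with $1.95\Delta$ colors, and Bayesian matching under edge arrivals admits a polynomial-time $0.506$-approximation of the optimal online policy, improving on $1/2$.
Finally, we show that no scheme exceeds $4/5$ on bipartite graphs.
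\end{abstract}

\section{Introduction}

\emph{Online rounding} separates the design of an online algorithm into two tasks: maintaining a fractional solution, and turning it into an integral one as it is revealed.
For matching, the second task is to select each edge $e$ with probability at least $\rho\,x_e$, where $x$ is a fractional matching that is not known in advance.
We call a scheme with this guarantee \emph{$\rho$-competitive}.

The best known factor depends on how $x$ arrives.
For bipartite graphs in which the vertices of one side arrive with all their edges, Naor, Srinivasan, and Wajc~\cite{NSW} obtained $0.652$, and Harris, Li, Raju, and Valieva~\cite{HLRV} recently obtained $0.68$.
When the vertices of both sides of a bipartite graph arrive, Saberi and Wajc~\cite{SW} obtained about $0.527$.
In the most demanding model the edges arrive one at a time.
Here Blikstad, Svensson, Vintan, and Wajc~\cite{BSVW} achieve $1-o(1)$, but only if the total value between any two vertices is $o(1)$.

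A prominent application is \emph{online edge coloring}.
The greedy algorithm uses at most $2\Delta-1$ colors on any multigraph of maximum degree $\Delta$, and Bar-Noy, Motwani, and Naor~\cite{BMN} showed that this is optimal for small $\Delta$.
For simple graphs with $\Delta=\omega(\log n)$, a long line of work led to $(1+o(1))\Delta$ colors~\cite{BSVW}.
That result does not extend to multigraphs, where a bundle of parallel edges behaves like one edge of large value.
Indeed, coloring multigraphs online is essentially equivalent to rounding unrestricted fractional matchings~\cite{NSW}.
Offline, $3\Delta/2$ colors always suffice~\cite{Shannon}.

There is a simple baseline for edge arrivals.
If each earlier edge $f$ has been selected with probability exactly $x_f/2$, a union bound shows that both endpoints of the new edge $e$ are unmatched with probability at least $x_e$.
The scheme can therefore select $e$ with probability exactly $x_e/2$ as well.
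To our knowledge, nothing better was known for unrestricted solutions, even in bipartite graphs.
Can the factor $1/2$, and with it the greedy bound for multigraphs, be beaten under edge arrivals?

We show that it can.
Our main result concerns \emph{general graphs}.

\begin{theorem}\label{thm:general}
There is a $0.513$-competitive online rounding scheme for matching in general graphs under edge arrivals.
\end{theorem}

The union bound is tight only if the two endpoints are never matched at the same time.
To improve on it, we need a \emph{lower} bound on the probability that both are matched, and the adaptive baseline offers no handle on this probability.
Byrka and Shin~\cite{BS} faced a similar obstacle when rounding edge covers online.
They let a private random threshold at each vertex mark an edge \emph{unconditionally} with some probability.
These marks are independent across vertices, and they certify that a vertex is covered whatever the adaptive decisions are.

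We carry this idea from covering to packing.
A marked edge can always be added to a cover, but it cannot always be added to a matching.
We therefore let a random half of the vertices stay out of the matching until each makes a single unconditional proposal.
Any other vertex that receives a proposal is certainly matched afterwards, either by this proposal or by an earlier edge.
We show that any two vertices are unavailable together with constant probability, even when they compete for the proposals of common neighbors.
The resulting slack lets an adaptive step raise the probability of every edge above $x_e/2$.

For \emph{bipartite graphs}, keeping a vertex out of the matching can only help the other side to stay unmatched.
This gives a larger factor, which also improves on the bound of~\cite{SW} for the easier model of two-sided vertex arrivals.

\begin{theorem}\label{thm:bipartite}
There is a $\frac{1+\e^{-2}}{2}$-competitive online rounding scheme for matching in bipartite graphs under edge arrivals.
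\end{theorem}

Both schemes can be run in polynomial time at an arbitrarily small additive loss.
Through the reduction of Cohen, Peng, and Wajc~\cite{CPW}, extended to multigraphs in~\cite{NSW}, they beat the greedy algorithm for edge coloring.

\begin{theorem}\label{thm:coloring}
There are a constant $C$ and a polynomial-time randomized online algorithm with the following guarantee.
Suppose that the edges of an $n$-vertex multigraph arrive in an order fixed by an oblivious adversary, and that a bound $\Delta\ge C\log n$ on its maximum degree is known.
Then the algorithm properly colors the edges, using at most $1.95\Delta$ colors with probability at least $1-1/n$.
For bipartite multigraphs, $1.77\Delta$ colors suffice.
\end{theorem}

Our second application is \emph{Bayesian matching under edge arrivals}, where the edges have independent random weights and the benchmark is the optimal online policy.
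Braverman, Derakhshan, and Molina Lovett~\cite{BDM} gave a $1/2$-approximation for bipartite graphs, and we know of no subsequent improvement.

\begin{theorem}\label{thm:bayes}
There is a polynomial-time $0.506$-approximation of the optimal online policy for Bayesian matching under edge arrivals in general graphs.
\end{theorem}

Finally, we give upper bounds of $2/3$ for general graphs and $4/5$ for bipartite graphs.
We do not determine the optimal factor in either case.

\paragraph{Related Work}
Our adaptive step normalizes by the probability that both endpoints are available, as Ezra, Feldman, Gravin, and Tang~\cite{EFGT} do for \emph{online contention resolution}.
They also improve on a union bound by showing that both endpoints are matched with constant probability; see also~\cite{MMG}.
In their setting the input activates the edges independently, and the resulting factors are below $1/2$.
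In ours, the scheme has to create the independence itself.
Independent proposals by vertices appear in~\cite{BDM,NSW}, and comparisons with a less adaptive process appear in~\cite{PPSW,SW}.

For edge coloring of simple graphs, see~\cite{CPW,SW,KLSST,BSVW,BSVW2}.
For multigraphs, improvements on the greedy algorithm were known for random arrival orders~\cite{AMSZ} and for one-sided vertex arrivals in bipartite graphs~\cite{NSW}.
Approximating the optimal online policy for matching was first studied in~\cite{PPSW}, and factors well above $1/2$ are known for one-sided vertex arrivals~\cite{BDM,NSW,BDPSW}.
We also note that $1/2$ is optimal under edge arrivals if the algorithm must \emph{find} a large matching, even a fractional one~\cite{GKMSW}.
That bound does not apply to rounding, where the fractional solution is supplied.

\section{Preliminaries}

Let $G=(V,E)$ be a graph, possibly with parallel edges but without loops, and let $\delta(v)$ be the set of edges incident to $v$.
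A \emph{fractional matching} is a vector $x\in[0,1]^E$ with $\sum_{e\in\delta(v)}x_e\le1$ for all $v\in V$.
We ignore edges of value $0$.

An oblivious adversary fixes $G$, $x$, and an order $\prec$ on $E$.
The edges are revealed in this order together with their values.
When $e$ is revealed, the scheme decides irrevocably whether to insert it into its matching $M$.
The scheme is \emph{$\rho$-competitive} if
\[
\Pr[e\in M]\ge\rho\,x_e\qquad\text{for every }e\in E.
\]
The \emph{load} of a vertex $v$ at the arrival of $e$ is
\[
\ell_e(v):=\sum_{f\in\delta(v),\ f\prec e}x_f .
\]
Thus $\ell_e(v)+x_e\le1$ for both endpoints $v$ of $e$.
Whenever we consider the arrival of $e$, words such as ``matched'' refer to the moment just before the decision on $e$.

Our schemes use probabilities that are determined by the input seen so far.
We first treat these as known exactly, and in Section~\ref{sec:app} we estimate them by simulation.
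Running times count operations on real numbers and uniform random samples as single steps.

\section{0.513-Competitive Rounding Scheme}\label{sec:general}

In this section we prove Theorem~\ref{thm:general}.
For that theorem we may assume that $x_e\le\tau:=0.001$ for all $e$.
To see this, split each edge into at most $1/\tau$ parallel copies of value at most $\tau$, present them consecutively, and select the edge if one of its copies is selected.
A matching contains at most one copy, so the selection probabilities of the copies add up.

\paragraph{Scheme Description}
The scheme has parameters $p\in(0,1/2]$ and $c\in[1/2,1]$.
Here we take $p:=1/2$ and $c:=0.513$; Section~\ref{sec:app} uses a second choice.

Each vertex independently becomes a \emph{sender} with probability $p$ and a \emph{receiver} otherwise.
Each sender $v$ draws an independent threshold $Z_v$ uniformly from $(0,1]$.
At the arrival of an edge $e$, a vertex $v$ is
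\begin{itemize}
\item \emph{asleep} if it is a sender and $Z_v>\ell_e(v)$, and \emph{awake} otherwise;
\item \emph{ready} if it is awake and unmatched.
\end{itemize}
A sender $v$ \emph{proposes on} $e\in\delta(v)$ if $\ell_e(v)<Z_v\le\ell_e(v)+x_e$.
So a sender proposes at most once, and it is awake from then on.

The edge $e$ is \emph{marked unconditionally} if one endpoint proposes on it and the other is a receiver.
If both endpoints are ready, $e$ is instead \emph{marked conditionally} with probability $q_e$, using a fresh coin.
These two cases exclude each other, because a proposing vertex is asleep when $e$ arrives.
A marked edge is inserted into $M$ if both endpoints are unmatched.

To specify $q_e$, define
\[
\varphi_e:=\frac{\Pr[e\text{ is marked unconditionally and inserted}]}{x_e},
\qquad
r_e:=\Pr[\text{both endpoints of $e$ are ready}].
\]
These are deterministic numbers that depend only on the input up to $e$.
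We have
\begin{equation}\label{eq:marginal}
\Pr[e\in M]=\varphi_e\,x_e+r_e\,q_e,
\end{equation}
and we set
\begin{equation}\label{eq:q}
q_e:=\frac{(c-\varphi_e)\,x_e}{r_e}.
\end{equation}
Algorithm~\ref{alg:general} summarizes the scheme.

\begin{algorithm}[t]
\caption{Rounding scheme for general graphs}\label{alg:general}
\KwIn{A fractional matching $x$ revealed edge by edge; parameters $p$ and $c$}
\KwOut{A matching $M$}
$M\gets\emptyset$\;
\For{each vertex $v$, when it first appears}{
  Make $v$ a sender with probability $p$, and a receiver otherwise\;
  If $v$ is a sender, draw $Z_v$ uniformly from $(0,1]$\;
}
\For{each arriving edge $e$}{
  \uIf{one endpoint proposes on $e$ and the other is a receiver}{
    Mark $e$\;
  }
  \ElseIf{both endpoints are ready}{
    Mark $e$ with probability $q_e$, defined in \eqref{eq:q}\;
  }
  \If{$e$ is marked and both endpoints are unmatched}{
    $M\gets M\cup\{e\}$\;
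  }
}
\Return{$M$}\;
\end{algorithm}

\paragraph{Analysis}
The output is a matching by construction, and \eqref{eq:marginal} and \eqref{eq:q} give $\Pr[e\in M]=c\,x_e$.
What must be proved is that $q_e$ is a probability.
Each endpoint proposes on $e$ with probability $p\,x_e$, independently of the role of the other endpoint.
Hence
\begin{equation}\label{eq:phi}
\varphi_e\le2p(1-p)\le\tfrac12,
\end{equation}
and the numerator in \eqref{eq:q} is nonnegative.
The key lemma bounds the denominator from below.
It allows an error $\eta$, which we will need for the polynomial-time implementation.

\begin{lemma}\label{lem:main}
Let $e=uv$ and $\eta\ge0$.
Suppose that the scheme has processed the edges $f\prec e$ with fixed numbers $q_f\in[0,1]$ such that
\begin{equation}\label{eq:invariant}
(c-\eta)\,x_f\le\Pr[f\in M]\le c\,x_f\qquad\text{for all }f\prec e.
\end{equation}
Let $\lambda_u:=1-\ell_e(u)$ and $\lambda_v:=1-\ell_e(v)$, and let $y$ be the total value of the edges between $u$ and $v$ that precede $e$.
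Then
\[
r_e\ge1-2c+(c-p)(\lambda_u+\lambda_v)+\max\{(c-\eta)\,y,\ g_p(y)\},
\]
where $g_p(y):=p^2(1-p)^2\,(\tfrac12-y)(1-y)(1+py)$.
\end{lemma}

\begin{proof}
Let $\calU_u$ be the event that $u$ is not ready at the arrival of $e$, and define $\calU_v$ likewise.
The vertex $u$ is asleep with probability $p\lambda_u$.
By \eqref{eq:invariant}, it is matched with probability at most $c(1-\lambda_u)$.
Thus $\Pr[\calU_u]\le c-(c-p)\lambda_u$, and the same holds for $v$.
By inclusion--exclusion,
\begin{equation}\label{eq:ie}
r_e\ge1-2c+(c-p)(\lambda_u+\lambda_v)+\Pr[\calU_u\cap\calU_v].
\end{equation}
At most one edge between $u$ and $v$ is selected, and selecting one makes both vertices matched.
So \eqref{eq:invariant} gives $\Pr[\calU_u\cap\calU_v]\ge(c-\eta)y$.
It remains to show that $\Pr[\calU_u\cap\calU_v]\ge g_p(y)$.

An edge at a sender can be marked only if the sender proposes on it or is already awake.
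Hence a vertex that is asleep is unmatched.
Now suppose that $w$ proposes on an edge $f=uw$ and that $u$ is a receiver.
Then $f$ is marked and $w$ is unmatched, so either $u$ was already matched or $f$ is inserted.
In both cases $u$ is matched afterwards, regardless of all conditional marks.

Let $\calH_u$ be the event that some $w\notin\{u,v\}$ proposes on an edge $f\prec e$ incident to $u$, and define $\calH_v$ likewise.
We have just shown that $\calU_u$ contains the event
\[
\calU'_u:=\{u\text{ is asleep}\}\ \cup\ \bigl(\{u\text{ is a receiver}\}\cap\calH_u\bigr),
\]
and similarly $\calU_v\supseteq\calU'_v$.
Let $\Omega$ denote the roles and thresholds of all vertices other than $u$ and $v$.
It determines $\calH_u$ and $\calH_v$.
Given $\Omega$, the events $\calU'_u$ and $\calU'_v$ are independent, and
\[
\Pr[\calU'_u\mid\Omega]=p\lambda_u+(1-p)\,\one[\calH_u].
\]
For the analysis, introduce events $\calD_u$ and $\calD_v$ of probabilities $p\lambda_u$ and $p\lambda_v$, independent of each other and of everything else.
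Since $\Pr[\calH_u\cup\calD_u\mid\Omega]\le\one[\calH_u]+p\lambda_u$, we have
\[
\Pr[\calU'_u\mid\Omega]\ge(1-p)\Pr[\calH_u\cup\calD_u\mid\Omega].
\]
Multiplying by the same inequality for $v$ and averaging over $\Omega$ yields
\begin{equation}\label{eq:hits}
\Pr[\calU_u\cap\calU_v]\ge(1-p)^2\,\Pr\bigl[(\calH_u\cup\calD_u)\cap(\calH_v\cup\calD_v)\bigr].
\end{equation}

The two events on the right can be negatively correlated, since a common neighbor proposes to at most one of $u$ and $v$.
The next proposition limits this effect.

\begin{proposition}\label{prop:bins}
Let $0\le A\le p\le1/2$.
Finitely many balls are thrown independently.
Ball $w$ lands in the first bin with probability $\alpha_w$, in the second bin with probability $\gamma_w$, and in neither bin otherwise.
Suppose that $\alpha_w+\gamma_w\le p$ for all $w$ and that $\sum_w\alpha_w=\sum_w\gamma_w=A$.
Then both bins are nonempty with probability at least $A\,(A-p/2)\,(1+p-A)$.
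\end{proposition}

\begin{proof}
Let $P$ be this probability, let $X$ and $Y$ be the numbers of balls in the two bins, and put $s_w:=\alpha_w+\gamma_w$.
For nonnegative integers $X$ and $Y$,
\[
\one[X\ge1,\ Y\ge1]\ \ge\ XY\Bigl(1-\frac{X+Y-2}{2}\Bigr).
\]
Indeed, the right side is $0$ if $XY=0$, is $1$ if $(X,Y)\in\{(1,1),(1,2),(2,1)\}$, and is at most $0$ otherwise.

Expand $XY$ as a sum over the ordered pairs $(w,w')$ of distinct balls with $w$ in the first bin and $w'$ in the second.
Given that $w$ and $w'$ land in this way, $X+Y-2$ counts the other balls that land in a bin, so its mean is $2A-s_w-s_{w'}$.
Therefore
\begin{align*}
P&\ge\sum_{w\ne w'}\alpha_w\gamma_{w'}\Bigl(1-A+\frac{s_w+s_{w'}}{2}\Bigr)\\
&=(1-A)\Bigl(A^2-\sum_w\alpha_w\gamma_w\Bigr)+\frac12\sum_ws_w\bigl(\alpha_w(A-\gamma_w)+\gamma_w(A-\alpha_w)\bigr)\\
&=(1-A)A^2+\sum_w\Bigl(\frac{A}{2}s_w^2-(1-A+s_w)\,\alpha_w\gamma_w\Bigr)\\
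&\ge(1-A)A^2-\frac14\sum_ws_w^2\,(1-3A+s_w),
\end{align*}
where the last step uses $\alpha_w\gamma_w\le s_w^2/4$.
The function $s\mapsto s(1-3A+s)$ is convex and vanishes at $0$.
Its value at $p$ is nonnegative, because $1-3A+p\ge1-2p\ge0$.
So it is at most $p(1-3A+p)$ on $[0,p]$.
As $\sum_ws_w=2A$, we conclude that
\[
P\ge(1-A)A^2-\frac{Ap}{2}(1-3A+p)=A\Bigl(A-\frac p2\Bigr)(1+p-A).\qedhere
\]
\end{proof}

We apply the proposition with one ball for each vertex $w\notin\{u,v\}$.
It lands in the first bin if $w$ proposes on an edge to $u$ preceding $e$, and in the second bin if $w$ proposes on an edge to $v$ preceding $e$.
Thus $\alpha_w$ and $\gamma_w$ are $p$ times the total values of these two sets of edges.
Since the load of $w$ is at most $1$, we have $\alpha_w+\gamma_w\le p$.

We add one ball that lands in the first bin exactly when $\calD_u$ occurs, and one that lands in the second bin exactly when $\calD_v$ occurs.
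All the balls are independent, and
\[
\sum_w\alpha_w=p\,(\ell_e(u)-y)+p\lambda_u=p(1-y).
\]
The same holds for $\sum_w\gamma_w$.
Proposition~\ref{prop:bins} with $A=p(1-y)$ shows that the right side of \eqref{eq:hits} is at least $g_p(y)$.
Together with \eqref{eq:ie}, this proves Lemma~\ref{lem:main}.
\end{proof}

We record the resulting bounds for our two choices of parameters.

\begin{corollary}\label{cor:numbers}
In the setting of Lemma~\ref{lem:main}, let $\eta\le0.001$.
\begin{enumerate}
\item[(a)] If $p=1/2$ and $c=0.513$, then $r_e\ge0.0009$.
\item[(b)] If $p=1/4$ and $c=0.507$, then $r_e\ge0.0009+c\min\{\lambda_u,\lambda_v\}$.
\end{enumerate}
\end{corollary}

\begin{proof}
On $[0,1/2]$ the function $g_p$ is decreasing, since $\frac12-y$ and $(1-y)(1+py)$ are both nonnegative and decreasing there.

For (a), if $y\ge1/19$ then $(c-\eta)y\ge0.512/19>0.0269$.
Otherwise
\[
g_p(y)\ge g_p(1/19)=\frac1{16}\cdot\frac{17}{38}\cdot\frac{18}{19}\cdot\frac{39}{38}>0.027 .
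\]
Since $1-2c=-0.026$ and $c>p$, the claim follows.

For (b), if $y\ge1/32$ then $(c-\eta)y\ge0.506/32>0.015$.
Otherwise
\[
g_p(y)\ge g_p(1/32)=\frac9{256}\cdot\frac{15}{32}\cdot\frac{31}{32}\cdot\frac{129}{128}>0.016 .
\]
Here $1-2c=-0.014$, and $(c-p)(\lambda_u+\lambda_v)\ge0.514\min\{\lambda_u,\lambda_v\}$.
\end{proof}

The main theorem now follows by induction.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Suppose that $q_f\in[0,1]$ and $\Pr[f\in M]=c\,x_f$ for all $f\prec e$.
Corollary~\ref{cor:numbers}(a) with $\eta=0$ gives $r_e\ge0.0009$.
With \eqref{eq:phi} and $x_e\le\tau$, this implies
\[
0\le q_e\le\frac{0.513\cdot0.001}{0.0009}<1 .
\]
So the scheme is well defined at $e$, and \eqref{eq:marginal} gives $\Pr[e\in M]=c\,x_e$.
\end{proof}

\section{\texorpdfstring{$\frac{1+\e^{-2}}{2}$}{(1+exp(-2))/2}-Competitive Rounding Scheme for Bipartite Graphs}\label{sec:bipartite}

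In this section $G$ is bipartite, and $c:=(1+\e^{-2})/2$.
The scheme does not need to know the bipartition, and it does not split edges.

\paragraph{Scheme Description}
Every vertex now starts asleep.
For $t\in[0,1]$, define
\[
b(t):=\frac{1-\e^{-2t}}{2},\qquad h(t):=t-b(t).
\]
Then $h'=2b$, and $h$ is an increasing bijection from $[0,1]$ to $[0,c]$.
Each vertex $v$ draws an independent threshold $Z_v$ uniformly from $(0,1]$.
For an endpoint $v$ of the arriving edge $e$, let
\[
a_v:=h^{-1}\bigl(c\,\ell_e(v)\bigr),\qquad d_v:=h^{-1}\bigl(c\,\ell_e(v)+c\,x_e\bigr)-a_v .
\]
The vertex $v$ is \emph{awake} if $Z_v\le a_v$, and it \emph{wakes up on} $e$ if $a_v<Z_v\le a_v+d_v$.
As before, it is \emph{ready} if it is awake and unmatched.

The edge $e$ is \emph{eligible} if one endpoint wakes up on $e$ and the other is awake or also wakes up on $e$.
An eligible edge is marked with probability $q_e:=c\,x_e/r_e$, where now
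\[
r_e:=\Pr[e\text{ is eligible and both endpoints are unmatched}].
\]
A marked edge is inserted if both endpoints are unmatched.
See Algorithm~\ref{alg:bipartite}.

\begin{algorithm}[t]
\caption{Rounding scheme for bipartite graphs}\label{alg:bipartite}
\KwIn{A fractional matching $x$ of a bipartite graph, revealed edge by edge}
\KwOut{A matching $M$}
$M\gets\emptyset$\;
\For{each vertex $v$, when it first appears}{
  Draw $Z_v$ uniformly from $(0,1]$\;
}
\For{each arriving edge $e$}{
  \If{$e$ is eligible}{
    Mark $e$ with probability $q_e=c\,x_e/r_e$\;
  }
  \If{$e$ is marked and both endpoints are unmatched}{
    $M\gets M\cup\{e\}$\;
  }
}
\Return{$M$}\;
\end{algorithm}

\paragraph{Analysis}
We have $\Pr[e\in M]=r_eq_e=c\,x_e$, provided that $q_e\le1$.
Theorem~\ref{thm:bipartite} therefore follows by induction from the next lemma.

\begin{lemma}\label{lem:bipartite}
Let $e=uv$.
Suppose that the edges $f\prec e$ have been processed with fixed numbers $q_f\in[0,1]$ such that $\Pr[f\in M]\le c\,x_f$.
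Then $r_e\ge c\,x_e$.
\end{lemma}

\begin{proof}
A vertex that is not awake has no marked edge so far, so it is unmatched.
Hence
\[
\Pr[v\text{ is ready}]=a_v-\Pr[v\text{ is matched}]\ge a_v-c\,\ell_e(v)=b(a_v).
\]
We claim that this bound survives conditioning on $u$:
\begin{equation}\label{eq:monotone}
\Pr[v\text{ is ready}\mid u\text{ wakes up on }e]\ge b(a_v).
\end{equation}
Fix all marking coins and all thresholds other than $Z_u$.
The matching is obtained by running the greedy algorithm on the sequence of marked edges.
Replacing $Z_u$ by any value in $(a_u,a_u+d_u]$ deletes the earlier edges at $u$ from this sequence and changes no other mark.
So it suffices to show that if $v$ is unmatched in the original run, then it is unmatched in the modified run.

This is the monotonicity of greedy matching under vertex deletion, familiar from the analysis of \textsc{Ranking}~\cite{KVV,BM}; we include the argument.
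Let $L\ni u$ and $R\ni v$ be the two sides.
Let $F$ and $F'$ be the sets of unmatched vertices in the original and modified runs, where $u$ is excluded from $F'$ from the start.
We show that
\[
F'\cap L\subseteq F\qquad\text{and}\qquad F\cap R\subseteq F'
\]
hold at all times.
They hold initially.
Consider a marked edge $ij$ with $i\in L$ and $j\in R$.
If both runs or neither run select it, the inclusions are preserved.
If only the original run selects it, then $j\in F'$ and hence $i\notin F'$, so removing $i$ and $j$ from $F$ preserves them.
If only the modified run selects it, then $i\in F$ and hence $j\notin F$, so removing $i$ and $j$ from $F'$ preserves them.
This proves \eqref{eq:monotone}.

Write $b_u:=b(a_u)$ and $b_v:=b(a_v)$.
The event defining $r_e$ occurs if $u$ wakes up on $e$ and $v$ is ready, if the same holds with $u$ and $v$ exchanged, or if both wake up on $e$.
These three cases are disjoint, so \eqref{eq:monotone} and its symmetric version give
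\begin{equation}\label{eq:three}
r_e\ge d_ub_v+d_vb_u+d_ud_v=(b_u+d_u)(b_v+d_v)-b_ub_v .
\end{equation}
Since $b'\le1$, we have
\[
c\,x_e=h(a_u+d_u)-h(a_u)=\int_0^{d_u}2b(a_u+t)\,\dd t\le2b_ud_u+d_u^2 .
\]
That is, $(b_u+d_u)^2\ge b_u^2+c\,x_e$, and likewise for $v$.
By the Cauchy--Schwarz inequality,
\[
(b_u+d_u)(b_v+d_v)\ge\sqrt{(b_u^2+c\,x_e)(b_v^2+c\,x_e)}\ge b_ub_v+c\,x_e .
\]
Substituting into \eqref{eq:three} completes the proof.
\end{proof}

\section{Applications}\label{sec:app}

We first make the schemes efficient, using the standard device of estimating their probabilities by simulation.
We then prove Theorems~\ref{thm:coloring} and~\ref{thm:bayes}.

\paragraph{Polynomial-Time Implementation}
We consider three settings: Algorithm~\ref{alg:general} with the parameters of Corollary~\ref{cor:numbers}(a) and split edges, Algorithm~\ref{alg:general} with the parameters of Corollary~\ref{cor:numbers}(b) and no splitting, and Algorithm~\ref{alg:bipartite}.
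In the second setting, Corollary~\ref{cor:numbers}(b) gives
\begin{equation}\label{eq:qbayes}
q_e\le\frac{c\,x_e}{r_e}\le\frac{x_e}{\min\{\lambda_u,\lambda_v\}}\le1,
\end{equation}
so the induction in the proof of Theorem~\ref{thm:general} applies there too.

\begin{lemma}\label{lem:poly}
Let $\varepsilon\in(0,0.001]$.
In each of the three settings, the scheme can be made $(c-\varepsilon)$-competitive and run in time polynomial in $|E|$ and $1/\varepsilon$.
In the second setting we can also ensure that $q_e\le x_e/\min\{\lambda_u,\lambda_v\}$ always holds.
\end{lemma}

\begin{proof}
Put $\eta:=\varepsilon/2$ and $\theta:=\eta/1200$.
When the $t$-th edge $e=uv$ arrives, we repeatedly simulate the scheme on the earlier edges, using the numbers $q_f$ already chosen and fresh randomness.
The probabilities we need are conditioned at most on the roles and thresholds of $u$ and $v$, and such conditions can be imposed directly in a simulation.
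By Hoeffding's inequality, $O(\theta^{-2}\log(t/\varepsilon))$ simulations produce, for each of a constant number of quantities $z$, an estimate $\bar z\in[z,z+\theta]$, except with total probability $\varepsilon/(4t^2)$.
So all estimates are accurate with probability at least $1-\varepsilon/2$.

We always truncate $q_e$ to $[0,1]$, and in the second setting to $[0,x_e/\min\{\lambda_u,\lambda_v\}]$.
Condition on any outcome of the simulations in which all estimates are accurate.
The numbers $q_e$ are then fixed, and the actual run is independent of the simulations.
We show by induction that truncation has no effect and that \eqref{eq:invariant} holds.
The competitive ratio is then at least $(1-\varepsilon/2)(c-\eta)\ge c-\varepsilon$.

For Algorithm~\ref{alg:general}, we estimate $r_e$ and
\[
\varphi_e=p\Pr[v\text{ is an unmatched receiver}\mid u\text{ proposes on }e]
+p\Pr[u\text{ is an unmatched receiver}\mid v\text{ proposes on }e],
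\]
and we set $q_e:=(c-\bar\varphi_e)\,x_e/\bar r_e$.
By \eqref{eq:phi}, $0\le q_e\le c\,x_e/r_e$, so Corollary~\ref{cor:numbers} shows that no truncation occurs.
By \eqref{eq:marginal},
\[
\frac{\Pr[e\in M]}{x_e}=\varphi_e+(c-\bar\varphi_e)\frac{r_e}{\bar r_e}.
\]
This is at most $c$.
It is at least $c-\theta-\theta/r_e$, which is at least $c-\eta$ because $r_e\ge0.0009$.

For Algorithm~\ref{alg:bipartite}, write $r_e=d_ua_v\psi_v+d_va_u\psi_u+d_ud_v$.
Here $\psi_v$ is the probability that $v$ is unmatched given that $v$ is awake and $u$ wakes up on $e$, and $\psi_u$ is defined symmetrically.
A term with $a_v=0$ or $a_u=0$ is omitted.
By \eqref{eq:monotone} and the concavity of $b$, we have $\psi_v\ge b(a_v)/a_v\ge b(1)>1/3$, and likewise for $\psi_u$.
Substituting $\bar\psi_u$ and $\bar\psi_v$ thus gives a number $\hat r_e\in[r_e,(1+3\theta)r_e]$.
We set $q_e:=c\,x_e/\hat r_e$, which is at most $1$ by Lemma~\ref{lem:bipartite}.
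Then $(c-\eta)x_e\le\Pr[e\in M]\le c\,x_e$.
\end{proof}

\paragraph{Edge Coloring}
The following reduction is that of~\cite{CPW,NSW}.
We give a proof for general multigraphs under edge arrivals.

\begin{lemma}\label{lem:reduction}
Suppose that there is a $\rho$-competitive scheme with $\rho\ge1/2$ for general (respectively, bipartite) graphs.
For every $\varepsilon\in(0,1/8)$ there is a constant $T$ such that the following holds for all $\Delta\ge\varepsilon^{-2}$.
General (respectively, bipartite) $n$-vertex multigraphs of maximum degree at most $\Delta$ can be properly edge-colored online, using at most
\[
\Bigl(\frac1{\rho-2\varepsilon}+2\varepsilon\Bigr)\Delta+T
\]
colors with probability at least $1-Tn\,\e^{-\varepsilon^4\Delta}$.
\end{lemma}

\begin{proof}
Let $\Delta_i:=(1-\rho\varepsilon+2\varepsilon^2)^i\Delta$, and let $T$ be the first index with $\Delta_T\le\varepsilon\Delta$.
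For $0\le i<T$, level $i$ runs $k_i:=\lceil\varepsilon\Delta_i\rceil\le2\varepsilon\Delta_i$ independent copies of the scheme.
Each copy has a color of its own.

Every edge starts at level $0$.
An edge that reaches level $i<T$ is given to all copies at that level, with value $1/\Delta_i$.
If some copy selects it, it takes the color of the first such copy.
Otherwise it moves to level $i+1$.
Edges that reach level $T$ are colored greedily from a separate palette.
An edge that would raise a degree at level $i<T$ above $\Delta_i$ is sent directly to level $T$.
The coloring is always proper, since each color outside the greedy palette is used on a subset of a matching.

Fix the randomness of the levels below $i$, and suppose that the edges reaching level $i$ form a multigraph of maximum degree at most $\Delta_i$.
The input of level $i$ is then a fixed fractional matching.
For a vertex $v$, let $D$ be the number of its edges that move to level $i+1$.
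Then
\[
\E[D]\le\Delta_i(1-\rho/\Delta_i)^{k_i}\le\Delta_i\,\e^{-\rho\varepsilon}\le(1-\rho\varepsilon+\varepsilon^2)\Delta_i .
\]
Each copy selects at most one edge at $v$, so changing the output of one copy changes $D$ by at most $1$.
The bounded differences inequality~\cite{McD} states that such a function of $k_i$ independent variables exceeds its mean by $s$ with probability at most $\exp(-2s^2/k_i)$.
With $s=\varepsilon^2\Delta_i$, we get
\[
\Pr[D>\Delta_{i+1}]\le\exp(-\varepsilon^3\Delta_i)\le\exp(-\varepsilon^4\Delta).
\]
By a union bound, with the stated probability every level $i\le T$ has maximum degree at most $\Delta_i$.
In that case the number of colors is at most
\[
\sum_{i<T}k_i+2\Delta_T\le\frac{\varepsilon\Delta}{\rho\varepsilon-2\varepsilon^2}+T+2\varepsilon\Delta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coloring}]
We have $1/0.513<1.9494$ and $2/(1+\e^{-2})<1.762$.
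Apply Lemma~\ref{lem:reduction} to the schemes of Lemma~\ref{lem:poly}, with a sufficiently small constant $\varepsilon$ in both lemmas.
Then choose $C$ large enough to absorb the additive term $T$ and to make the failure probability at most $1/n$.
\end{proof}

\paragraph{Bayesian Matching}
Here the graph and the arrival order are known.
Each edge $e$ has an independent nonnegative weight with an explicitly given finite distribution, and $\pi_{e,\omega}>0$ denotes the probability that this weight is $\omega$.
The weight is revealed when $e$ arrives, and a policy must then decide whether to add $e$ to its matching.
The benchmark is the largest expected weight achieved by any such policy, with no limit on computation.

We use the linear program of~\cite{PPSW,BDM}, adapted to this model.
With $x_e:=\sum_\omega x_{e,\omega}$, it is
\begin{align*}
\text{maximize }&\sum_{e,\omega}\omega\,x_{e,\omega}\\
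\text{subject to }&0\le x_{e,\omega}\le\pi_{e,\omega}\bigl(1-\ell_e(v)\bigr),&&\forall e\in E,\ \forall\omega,\ \forall v\in e.
\end{align*}
Its optimum is an upper bound on the benchmark.
Indeed, let $x_{e,\omega}$ be the probability that a given policy selects $e$ with weight $\omega$.
An endpoint $v$ is then unmatched at the arrival of $e$ with probability $1-\ell_e(v)$, and this event is independent of the weight of $e$.
Summing the constraints over $\omega$ also shows that $(x_e)_{e\in E}$ is a fractional matching.

\begin{proof}[Proof of Theorem~\ref{thm:bayes}]
Solve the linear program, and round $(x_e)_{e\in E}$ by Algorithm~\ref{alg:general} with $p=1/4$ and $c=0.507$.
We use the implementation of Lemma~\ref{lem:poly} with $\varepsilon=0.001$, so $\Pr[e\in M]\ge0.506\,x_e$.

We couple the random choices of the scheme with the weights.
The thresholds are revealed lazily: an endpoint $v$ that is asleep at the arrival of $e=uv$ proposes on $e$ with probability $x_e/\lambda_v$, independently of the past.
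The edge $e$ can be marked in only two situations, which exclude each other and are determined before its weight is seen.
\begin{enumerate}
\item One endpoint, say $v$, is asleep and the other is a receiver. Then $e$ is marked if $v$ proposes, which has probability $t\,x_e$ with $t:=1/\lambda_v$.
\item Both endpoints are ready. Then $e$ is marked with probability $t\,x_e$, where $t:=q_e/x_e$.
\end{enumerate}
In both situations $t\le1/\min\{\lambda_u,\lambda_v\}$, so the constraints give $t\,x_{e,\omega}\le\pi_{e,\omega}$.
On seeing the weight $\omega$, we let the proposal or the conditional mark occur with probability $t\,x_{e,\omega}/\pi_{e,\omega}$.
In all other situations, endpoints that are asleep use fresh coins to decide whether to propose.

Given the past, the proposal or mark occurs with probability $\sum_\omega t\,x_{e,\omega}=t\,x_e$.
Hence $M$ has the same distribution as in the original scheme.
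Moreover, given the past and that $e$ is marked, the weight of $e$ is $\omega$ with probability $x_{e,\omega}/x_e$.
Whether a marked edge is inserted depends only on the past.
The expected weight of $M$ is therefore
\[
\sum_e\Pr[e\in M]\sum_\omega\omega\,\frac{x_{e,\omega}}{x_e}\ \ge\ 0.506\sum_{e,\omega}\omega\,x_{e,\omega}.\qedhere
\]
\end{proof}

\section{Upper Bounds}

A triangle with value $1/2$ on every edge shows that no scheme for general graphs is better than $2/3$-competitive, since a matching contains at most one of its edges.
In bipartite graphs, offline rounding loses nothing.
Online, the upper bound $2\sqrt2-2\approx0.828$ of~\cite{NSW} for one-sided vertex arrivals also applies to edge arrivals.
We lower it for edge arrivals by adapting the six-vertex instance that Byrka and Shin~\cite{BS} used for edge cover.

\begin{theorem}\label{thm:upper}
No online rounding scheme for bipartite graphs under edge arrivals is better than $4/5$-competitive.
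\end{theorem}

\begin{proof}
All edges have value $1/2$.
First reveal the edges $wu_1$, $wu_2$, $w'v_1$, and $w'v_2$.
Then reveal one of the four edges $u_iv_j$.
Each of the four resulting graphs is a path, and the values form a fractional matching.

Consider a $\rho$-competitive scheme after the first four edges.
Let $I$ and $I'$ indicate that $w$ and $w'$ are matched, so that $\E[I]\ge\rho$ and $\E[I']\ge\rho$.
The number of pairs $(u_i,v_j)$ with both vertices unmatched is
\[
(2-I)(2-I')\le\frac{(2-I)^2+(2-I')^2}{2}=4-\frac32(I+I').
\]
Its expectation is at most $4-3\rho$.
On the other hand, each of the four pairs may be the last edge, so each must be unmatched with probability at least $\rho/2$.
Thus $2\rho\le4-3\rho$, which gives $\rho\le4/5$.
\end{proof}

\begin{remark}
The optimal factor under edge arrivals therefore lies in $[0.513,\,2/3]$ for general graphs and in $[(1+\e^{-2})/2,\,4/5]$ for bipartite graphs.
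By Lemma~\ref{lem:reduction}, a $2/3$-competitive scheme would match Shannon's bound online up to lower-order terms when $\Delta=\omega(\log n)$.
Whether such a scheme exists remains open.
\end{remark}

\end{document}
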